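# Rough dispersion prevents blow-up in the mass-supercritical nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu+\dot w\,\Delta u+\kappa|u|^{2\sigma}u=0$ on $\mathbb R^d$, where $w$ is a continuous function of time. Belaouar, de Bouard and Debussche conjectured that white noise dispersion raises the blow-up threshold from $\sigma=2/d$ to $\sigma=4/d$. Large-data global existence was established only for $\sigma\le 2/d$. We prove that for almost every continuous $w$, in the sense of prevalence, the equation is globally well-posed in $H^1$ for all $2/d<\sigma\le4/d$ that are not energy-supercritical. For Brownian $w$ we prove almost sure global existence for supercritical powers in every dimension, reaching $\sigma=3/d$ when $d\le3$. In particular, arbitrarily weak white noise in the dispersion prevents blow-up in the three-dimensional focusing cubic equation.

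## 1. Introduction

Let $w:[0,\infty)\to\mathbb R$ be continuous and let $\kappa\in\mathbb R$. We consider, in mild form,
$$i\partial_tu+\dot w\,\Delta u+\kappa|u|^{2\sigma}u=0,\qquad u(0)=u_0\in H^1(\mathbb R^d).\tag{1}$$
For $w_t=t$, $\kappa>0$ and $\sigma\ge2/d$, solutions can blow up [Gl]. For Brownian $w$, (1) is the Stratonovich equation with *white noise dispersion*, which arises in fibre optics. The mass is conserved, but the energy is not.

### Previous results

For Brownian $w$, de Bouard and Debussche [BD] proved global well-posedness for $\sigma<2/d$. Debussche and Tsutsumi [DT] reached the critical power $\sigma=2$ in $d=1$. Chouk and Gubinelli [ChG] extended this to deterministic irregular paths, and Duboscq and Réveillac [DR] treated the critical power for fractional Brownian motion. Robert [R] proved large-data global well-posedness at the mass-critical power assuming only continuity of the local time, and developed a local theory for higher powers. All these global results rest on conservation of mass and stop at $\sigma=2/d$.

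From scaling and simulations, Belaouar, de Bouard and Debussche [BBD] conjectured that for white noise the critical power is $4/d$. This raises the basic question: **can rough dispersion prevent blow-up, for large data, at any power $\sigma>2/d$?**

Supercritical results were announced in the preprint version of [DR] and in [Du]. They rely on Strichartz estimates that fail for every continuous path (Remark 6 below), and the published version of [DR] treats the critical power. Supercritical results are known for the averaged dispersion-managed equation, which has a conserved energy [CHL], and for periodic dispersion whose period is small in terms of the datum [CL]. Neither covers the question above.

### New results

Throughout we assume
$$\sigma>2/d,\qquad (d-2)\sigma\le2.\tag{2}$$
The solution class is specified in Section 2. Well-posedness means existence, uniqueness and continuous dependence in $H^1$.

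Give $C([0,\infty))$ the topology of locally uniform convergence. A Borel set $\mathcal G$ in this space is *prevalent* [HSY] if there is a random continuous path $W$ such that $\mathbb P(\varphi+W\in\mathcal G)=1$ for every continuous $\varphi$.

**Theorem 1 (almost every modulation).** There is a prevalent set $\mathcal G\subset C([0,\infty))$ with the following property. For every $w\in\mathcal G$, every $d\ge1$, every $\kappa$, and every $\sigma\le4/d$ satisfying (2), equation (1) is globally well-posed in $H^1(\mathbb R^d)$. For each $T$, the quantity $\sup_{t\le T}\|u(t)\|_{H^1}$ is bounded on bounded sets of data.

The endpoint $4/d$ is included. For $d\ge4$ the theorem covers the focusing energy-critical equation with arbitrary data.

**Theorem 2 (white noise dispersion).** Let $w=\nu\beta+\varphi$, where $\beta$ is a Brownian motion, $\nu\neq0$, and $\varphi\in H^1_{\rm loc}([0,\infty))$ is deterministic. Assume either

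- $d\le3$ and $2/d<\sigma\le3/d$, or
- $d\ge4$, $2/d<\sigma\le 8/(3d)$ and $\sigma<2/(d-2)$.

Then for every $\kappa$ and every $u_0\in H^1$, the solution of (1) is almost surely global.

For example, for every $\nu\ne0$ and every datum in $H^1(\mathbb R^3)$, the solution of
$$i\,du+\Delta u\,dt+\nu\,\Delta u\circ d\beta+|u|^2u\,dt=0$$
almost surely does not blow up.

A path on $[0,1]$ is *$\rho$-irregular* [CaG] if, for some $\gamma>1/2$, one has $|\int_Ie^{i\xi w_t}dt|\le C|I|^\gamma|\xi|^{-\rho}$ for all intervals $I$ and all $\xi\neq0$.

**Theorem 3 (Hölder modulations).** If $w\in C([0,1])$ is $\rho$-irregular with $\rho>2$, and $d\sigma<8\rho/(2\rho+1)$, then (1) is well-posed in $H^1$ on all of $[0,1]$. In particular, let $0<\delta<1/4$ and $d\sigma<4/(1+\delta)$. Then the conclusion holds for a prevalent set of $w\in C^\delta([0,1])$, and for almost every path of fractional Brownian motion with Hurst index $\delta$.

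**What is not proved.** These theorems answer the question above, and reach the conjectured exponent for generic continuous modulations. For Brownian motion itself, the powers between those of Theorem 2 and $4/d$ remain open, and the null set in Theorem 2 may depend on $u_0$. We do not treat $L^2$ data, and we do not prove blow-up for $\sigma>4/d$.

### Method

Galeati and Gubinelli [GG1] proved that a generic additive perturbation restores well-posedness of singular ODEs. Their idea is that averaging along a rough path gains derivatives, and that the gain survives for slowly varying arguments by nonlinear Young integration. The gain is prevalent because the underlying probabilistic estimates tolerate deterministic shifts of the path. We use this idea to exclude blow-up.

Put $U(z)=e^{iz\Delta}$ and
$$v(t)=U(-w_t)u(t),\qquad K(t)=\|\nabla u(t)\|_2^2,\qquad V(z,f)=\tfrac1{\sigma+1}\|U(z)f\|_{2\sigma+2}^{2\sigma+2}.$$
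Formally,
$$K'(t)=\kappa\,\partial_zV(w_t,v(t)).$$
Thus increments of $K$ are averages of a $z$-derivative along $w$. Averaging removes the derivative and leaves $\int V\,dz$. At fixed mass and for large $K$, this integral is $O(K^{(d\sigma-2)/2})$, which is at most linear in $K$ when $\sigma\le4/d$.

Related facts are the conservation of kinetic energy for the continuous resonant equation [FGH], and the use of sewing for almost conservation laws of modulated KdV [CGLLO].

Brownian local time is not differentiable in space. In that case we average by the Itô–Tanaka trick [FGP, GG1], and control the error by a stochastic interaction Morawetz inequality.

## 2. Local theory

This section adapts standard arguments [Caz]. The transfer of Strichartz estimates through the local time is as in [R].

### Notation and basic estimates

Write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and $F(f)=|f|^{2\sigma}f$. Set
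$$a=d\sigma-2>0,\qquad q=2\sigma+2,\qquad \frac1r=\frac12-\frac2{dq},\qquad r_*=d\sigma(\sigma+1).$$
Then $2<r<r_*<\infty$, and
$$\frac1{r'}=\frac1r+\frac{2\sigma}{r_*},\qquad \frac dr-\frac d{r_*}=\frac a{2\sigma}\in(0,1].$$
We use the classical dispersive and Strichartz estimates
$$\|U(z)f\|_p\lesssim|z|^{-d(1/2-1/p)}\|f\|_{p'}\quad(2\le p\le\infty),\qquad \|U(z)f\|_{L^q_z(\mathbb R;L^r)}\lesssim\|f\|_2.\tag{3}$$

For $N\ge1$ let $\|f\|_{p,N}=\|f\|_p+N^{-1}\|\nabla f\|_p$. The Gagliardo–Nirenberg–Sobolev inequality gives $\|f\|_{r_*}^{2\sigma}\lesssim N^a\|f\|_{r,N}^{2\sigma}$. By Hölder's inequality,
$$\begin{aligned}\|F(f)\|_{r',N}&\lesssim N^a\|f\|_{r,N}^{q-1},\\ \|F(f)-F(g)\|_{r'}&\lesssim N^a(\|f\|_{r,N}+\|g\|_{r,N})^{q-2}\|f-g\|_r.\end{aligned}\tag{4}$$
With $\mu=\min(1,2\sigma)$, the real derivative of $F$ satisfies
$$|F'(\zeta)-F'(\zeta')|\lesssim|\zeta-\zeta'|^\mu(|\zeta|+|\zeta'|)^{2\sigma-\mu}.\tag{5}$$
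Hence $F:W^{1,r}\to W^{1,r'}$ is continuous.

If $\|f\|_{2,N},\|g\|_{2,N}\le R$, then, with constants depending on $R$ but not on $N$,
$$\sup_zV(z,f)\lesssim N^{a+2},\qquad \int V(z,f)\,dz\lesssim N^a,\qquad \int|V(z,f)-V(z,g)|\,dz\lesssim N^a\|f-g\|_2.\tag{6}$$
The first bound is Gagliardo–Nirenberg. For the third, apply
$$\big|\|f_1\|_q^q-\|f_2\|_q^q\big|\lesssim(\|F(f_1)\|_{r'}+\|F(f_2)\|_{r'})\|f_1-f_2\|_r$$
to $f_1=U(z)f$ and $f_2=U(z)g$, then use (4), Hölder in $z$, and (3). The second is the case $g=0$.

### Solutions

A *solution* of (1) is a function $u\in C_tH^1\cap L^q_{t,\rm loc}W^{1,r}$ such that $v(t)=U(-w_t)u(t)$ satisfies
$$v(t)=v(0)+i\kappa\int_0^tU(-w_s)F(u(s))\,ds.\tag{7}$$
Since $W^{1,r'}\subset L^2$, the path $v$ is absolutely continuous in $L^2$. Mass is conserved, because $\frac d{dt}\|v\|_2^2=2\kappa\langle iF(u),u\rangle=0$.

The *local time* $L_I$ of $w$ on a compact interval $I$ is defined, when it exists, by
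$$\int_Ig(w_t)\,dt=\int g(z)L_I(z)\,dz.$$
Put $\ell(I)=\|L_I\|_\infty$. Call $w$ *admissible* if these local times exist and $\ell(I)\to0$ as $|I|\to0$, uniformly for $I$ in bounded sets. Brownian paths are almost surely admissible, by joint continuity of Brownian local time.

**Lemma 4.** Let $w$ be admissible and $R\ge1$. There are $\eta,C>0$, depending only on $d,\sigma,\kappa,R$, with the following property. If $I=[s,t]$, $N\ge1$, $\|f\|_{2,N}\le R$ and $N^a\ell(I)\le\eta$, then there is a solution on $I$ with $u(s)=f$, and
$$\sup_{t'\in I}\|v(t')-v(s)\|_{2,N}\le CN^a\ell(I).\tag{8}$$
Solutions are unique and depend continuously on the datum. If the maximal existence time $T^*$ is finite, then $K(t)\to\infty$ as $t\uparrow T^*$.

*Proof.* Write $\ell=\ell(I)$. The definition of $L_I$, estimate (3) and duality give
$$\|U(w_\cdot)f\|_{L^q_IL^r}\le C_0\ell^{1/q}\|f\|_2,\qquad \Big\|\int_IU(-w_\tau)G(\tau)\,d\tau\Big\|_2\le C_0\ell^{1/q}\|G\|_{L^{q'}_IL^{r'}}.\tag{9}$$
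Also $\|\phi\circ w\|_{L^q(I)}\le\ell^{1/q}\|\phi\|_{L^q(\mathbb R)}$. By duality, the image under $w$ of a measure $g(\tau)d\tau$ on $I$ has a density of $L^{q'}$ norm at most $\ell^{1/q}\|g\|_{q'}$. The Hardy–Littlewood–Sobolev inequality therefore yields
$$\iint_{I^2}|w_\tau-w_{\tau'}|^{-2/q}|g_1(\tau)g_2(\tau')|\,d\tau\,d\tau'\lesssim\ell^{2/q}\|g_1\|_{q'}\|g_2\|_{q'}.$$
With the dispersive estimate this gives
$$\Big\|\int_s^{\cdot}U(w_\cdot-w_\tau)G(\tau)\,d\tau\Big\|_{L^q_IL^r}\lesssim\ell^{2/q}\|G\|_{L^{q'}_IL^{r'}}.\tag{10}$$

Consider the set of $u$ with $\big\|\,\|u\|_{r,N}\big\|_{L^q(I)}\le2C_0R\ell^{1/q}$. It is complete for the $L^q_IL^r$ distance. On this set, (4) and (10) show that the Duhamel term has size $O(N^a\ell\cdot\ell^{1/q})$ and Lipschitz constant $O(N^a\ell)$. For small $\eta$ we obtain a fixed point. The second estimate in (9), with (4), gives continuity in $H^1$ and (8).

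The same difference estimate on short intervals gives uniqueness. Admissibility and mass conservation give the blow-up criterion.

For continuous dependence, let $f_n\to f$ in $H^1$ with $\|f_n\|_{2,N}\le R$. The contraction estimate gives $u_n\to u$ in $L^q_IL^r$. By interpolation, $u_n\to u$ in $L^q_IL^p$ for $r\le p<r_*$. Write
$$\nabla(F(u_n)-F(u))=F'(u_n)\nabla(u_n-u)+(F'(u_n)-F'(u))\nabla u.$$
The first term is absorbed as in the contraction estimate.

For the second, multiplication by $F'(u_n)-F'(u)$ is uniformly bounded from $L^qL^r$ to $L^{q'}L^{r'}$. It tends to zero on bounded compactly supported functions, by (5) and the inequalities $2\sigma q'<q$ and $2\sigma r'<r_*$. By density it tends to zero on $\nabla u$. Now (10) and (9) give convergence in $L^q_IW^{1,r}\cap C_IH^1$. Iteration extends this to compact subintervals of $[0,T^*)$. ∎

### The kinetic energy identity

Let $\Pi=e^{\varepsilon\Delta}$ and $V_\varepsilon(z,f)=V(z,\Pi f)$. Then $V_\varepsilon$ is $C^1$ on $\mathbb R\times L^2$ and satisfies (6) uniformly in $\varepsilon$. For $f\in H^1$ we have $V_\varepsilon\le V$ and $V_\varepsilon\to V$ pointwise.

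**Lemma 5.** Every solution satisfies
$$K(t)-K(s)=\kappa\lim_{\varepsilon\to0}\int_s^t\partial_zV_\varepsilon(w_\tau,v(\tau))\,d\tau.$$

*Proof.* By (7) and an integration by parts,
$$\frac d{dt}\|\nabla\Pi v\|_2^2=2\kappa\langle i\nabla F(u),\nabla\Pi^2u\rangle,\qquad \partial_zV_\varepsilon(w_t,v(t))=2\langle i\nabla F(\Pi u),\nabla\Pi u\rangle.$$
For almost every time, both pairings converge to $\langle i\nabla F(u),\nabla u\rangle$. By (4), both are bounded by the integrable function $C\|u\|_{W^{1,r}}^q$. Apply dominated convergence. ∎

**Remark 6.** No continuous path improves the scaling of the linear estimates. Let $0<\lambda\le1$. By pigeonholing, $w|_{[0,1]}$ spends time $\gtrsim_w\lambda^2$ within distance $\lambda^2$ of some point $z$. For $f=U(-z)(\lambda^{-d/2}e^{-|x/\lambda|^2})$ this gives
$$\|U(w_\cdot)f\|_{L^{p_1}([0,1];L^{p_2})}\gtrsim\lambda^{2/p_1-d(1/2-1/p_2)}\|f\|_2.$$
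So a Strichartz estimate requires $2/p_1\ge d(1/2-1/p_2)$; compare [R]. The exponents used in the two supercritical announcements mentioned in Section 1 violate this condition.

## 3. A deterministic criterion for global existence

A *dyadic interval of generation $j\ge0$* is an interval $[k2^{-j},(k+1)2^{-j}]$ with $k$ a nonnegative integer.

**Proposition 7.** Let $T\in\mathbb N$. Let $\lambda_j\ge1$ satisfy $\lambda_{j+i}\le C2^{i/4}\lambda_j$ for all $i,j\ge0$. Assume that for every dyadic $I\subset[0,T]$ of generation $j$, the local time is $C^1$ and
$$\|L_I\|_\infty\le A|I|\lambda_j,\qquad \|L_I'\|_\infty\le A|I|\lambda_j^2.\tag{11}$$
Assume also that there are integers $j_n\ge0$ such that
$$2^{an-j_n}\lambda_{j_n}\to0,\qquad \sum_n2^{(2-a)n}\lambda_{j_n}^{-2}=\infty.\tag{12}$$
Then (1) is well-posed in $H^1$ on $[0,T]$, with $H^1$ bounds that are uniform on bounded sets of data.

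*Proof.* An interval of length at most $2^{-j}$ is covered by two dyadic intervals of generation $j$. Hence $w$ is admissible on $[0,T]$.

Fix $R\ge1+\|u_0\|_{H^1}$. Constants below may depend on $R$, $A$ and the two sequences, but not on $n$. Let $t_n$ be the first time at which $\|\nabla u\|_2=2^n$. Consider $n\ge n_0$ for which $t_n$ exists in $[0,T]$, where $n_0$ is large and $2^{n_0-1}>R$. Put
$$N=2^n,\qquad j=j_n,\qquad \epsilon_n=N^a2^{-j}\lambda_j.$$
On $[0,t_n]$ we have $\|v\|_{2,N}\le R$. Since $\epsilon_n\to0$, estimate (8) applies on every subinterval of $[0,t_n]$ that lies in a dyadic interval of generation $j$.

*Step 1: a full dyadic interval.* Let $I\subset[0,t_n]$ be dyadic of generation $j$. For a dyadic $J\subset I$ with left endpoint $s_J$, define
$$A_J=\int_J\partial_zV_\varepsilon(w_t,v(s_J))\,dt=-\int V_\varepsilon(z,v(s_J))L_J'(z)\,dz.$$
The integration by parts is valid because $L_J$ is $C^1$ with compact support. By (6) and (11),
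$$|A_I|\lesssim N^a|I|\lambda_j^2.$$

Let $J^-$ and $J^+$ be the left and right halves of $J$, of generation $j+i$. Then
$$A_{J^-}+A_{J^+}-A_J=-\int\big(V_\varepsilon(z,v(s_{J^+}))-V_\varepsilon(z,v(s_J))\big)L'_{J^+}(z)\,dz.$$
By (6), (8) and (11), its absolute value is
$$\lesssim N^{2a}\ell(J^-)\|L'_{J^+}\|_\infty\lesssim N^{2a}2^{-2(j+i)}\lambda_{j+i}^3.$$
There are $2^{i-1}$ such intervals $J$. The sum of all these errors, over $i\ge1$, is therefore
$$\lesssim N^{2a}2^{-2j}\lambda_j^3\sum_{i\ge1}2^{-i/4}\lesssim\epsilon_nN^a|I|\lambda_j^2.$$

As $i\to\infty$, the sum of $A_J$ over generation $j+i$ converges to $\int_I\partial_zV_\varepsilon(w_t,v(t))\,dt$, by continuity. All the bounds are uniform in $\varepsilon$. By Lemma 5, the increment of $K$ across $I$ has absolute value at most $CN^a\lambda_j^2|I|$.

*Step 2: the doubling time.* Split $[t_{n-1},t_n]$ into dyadic intervals of generation $j$ and at most two partial ones. By (8), $K$ changes by at most $C\epsilon_nN^2\le N^2/8$ on each partial interval. Thus
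$$\tfrac34N^2=K(t_n)-K(t_{n-1})\le\tfrac14N^2+CN^a\lambda_j^2(t_n-t_{n-1}).$$
It follows that
$$t_n-t_{n-1}\gtrsim2^{(2-a)n}\lambda_{j_n}^{-2}.$$
By (12), the indices $n$ with $t_n\le T$ are bounded, uniformly over the data considered. Lemma 4 completes the proof. ∎

**Proof of Theorem 3.** Put $\theta=1/(2\rho)<1/4$ and $\Phi_I(\xi)=\int_Ie^{i\xi w_t}dt$. Then $|\Phi_I(\xi)|\lesssim\min(|I|,|I|^{1/2}|\xi|^{-\rho})$. Splitting the integral at $|\xi|=|I|^{-\theta}$ gives
$$\int|\xi|^k|\Phi_I(\xi)|\,d\xi\lesssim|I|^{1-(k+1)\theta},\qquad k=0,1.$$
Fourier inversion yields (11) with $\lambda_j=2^{\theta j}$.

The hypothesis $(a+2)(1+\theta)<4$ is equivalent to $a/(1-\theta)<(2-a)/(2\theta)$. Choose $b$ strictly between these two numbers. Then $j_n=\lceil bn\rceil$ satisfies (12), and Proposition 7 applies.

Finally, a prevalent path in $C^\delta$ is $\rho$-irregular for all $\rho<1/(2\delta)$ by [GG2]. The same holds almost surely for fractional Brownian motion with Hurst index $\delta$, by [CaG]. ∎

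## 4. Proof of Theorem 1

At the endpoint $a=2$, condition (12) does not allow $\lambda_j$ to grow exponentially. We therefore use a random path much rougher than fractional Brownian motion. As above, $\Phi_I(\xi)=\int_Ie^{i\xi w_t}dt$.

**Lemma 8.** Let $\mathcal G$ be the set of $w\in C([0,\infty))$ such that, for each $T\in\mathbb N$, there is $A<\infty$ with
$$\int(1+|\xi|)|\Phi_I(\xi)|\,d\xi\le A|I|(1+j)^{1/2}\tag{13}$$
for all $j$ and all dyadic $I\subset[0,T]$ of generation $j$. Then $\mathcal G$ is Borel and prevalent.

*Proof.* By Fatou's lemma, the left side of (13) is lower semicontinuous in $w$. Hence $\mathcal G$ is Borel.

Let $n_j\ge0$ be the largest integer with $16^{n_j}\le(1+j)^{1/2}$. Since $n_j\to\infty$, we can choose positive integers $M_n$ such that
$$\sum_{n\ge1}16^nM_n^{-1/2}\sum_{j:\,n_j<n}4^j<\infty.\tag{14}$$
Let $X_{n,k}$ be independent random variables with a common smooth density supported in $[-1,1]$. Let $W_n$ be the piecewise linear path with $W_n(k/M_n)=X_{n,k}$, and put
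$$W=\sum_{n\ge1}2^{-n}W_n.$$
The series converges uniformly.

Fix any continuous $\varphi$ and take $w=\varphi+W$. Let $\mathbb E_n$ denote expectation over $(X_{n,k})_k$ only. Each $W_n(t)$ is a convex combination of two independent variables, and one of the weights is at least $1/2$. Their characteristic function decays rapidly, so
$$|\mathbb E_n\Phi_I(\xi)|\lesssim|I|(1+2^{-n}|\xi|)^{-5}.\tag{15}$$
Given the other levels, $w_s$ and $w_t$ are independent when $|t-s|>2/M_n$. Hence, for $|I|\le1$,
$$\mathbb E|\Phi_I(\xi)-\mathbb E_n\Phi_I(\xi)|^2\le4/M_n.\tag{16}$$

Let $D_n=\{4^{n-1}<|\xi|\le4^n\}$ and
$$Z_T=\sum_{j\ge0}\ \sum_I\ \sum_{n>n_j}|I|^{-1}\int_{D_n}(1+|\xi|)\,|\Phi_I-\mathbb E_n\Phi_I|\,d\xi,$$
where $I$ ranges over the $T2^j$ dyadic intervals of generation $j$ in $[0,T]$. By (14) and (16), $\mathbb EZ_T<\infty$.

Now use $|\Phi_I|\le|I|$ on $\{|\xi|\le4^{n_j}\}$, and use (15) on each $D_n$ with $n>n_j$. This gives
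$$\int(1+|\xi|)|\Phi_I|\,d\xi\lesssim|I|\Big(16^{n_j}+\sum_n16^n2^{-5n}+Z_T\Big).$$
Thus $\varphi+W\in\mathcal G$ almost surely. ∎

For $w\in\mathcal G$, Fourier inversion gives (11) on every $[0,T]$ with $\lambda_j=(1+j)^{1/2}$. Since $a\le2$, the choice $j_n=3n$ satisfies (12):
$$2^{(a-3)n}(1+3n)^{1/2}\to0,\qquad \sum_n\frac{2^{(2-a)n}}{1+3n}=\infty.$$
Proposition 7 now proves Theorem 1. ∎

## 5. Proof of Theorem 2

Adding a constant to $w$ does not change (1). The Cameron–Martin theorem on each $[0,T]$ then reduces the problem to $\varphi=0$. Rescaling time reduces it to $\nu=1$, with $\kappa$ replaced by $\kappa/\nu^2$. So let $w=\beta$.

The solution is obtained pathwise by Picard iteration. It is therefore measurable in the datum and adapted.

The hypotheses give $0<a\le1$, with $a\le2/3$ if $d\ge4$. They also give
$$\alpha:=d\Big(\frac12-\frac1q\Big)=\frac{a+2}q<1.$$
**In this section, constants depend only on $d,\sigma,\kappa$ and $\|u_0\|_2$.** The main step is to prove
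$$\mathbb P(T^*\le h)\le Ch^{1/2},\qquad 0<h\le1.\tag{17}$$

Fix $h$, and take $N$ large, with $N\ge1/h$ and $N>\|\nabla u_0\|_2$. Put
$$\tau_N=\inf\{t<T^*:K(t)\ge N^2\},\qquad \tau=h\wedge\tau_N,$$
with $\inf\emptyset=\infty$. Then $\tau<T^*$, and (6) applies to $v(t)$ for $t\le\tau$, with $R=1+\|u_0\|_2$. Define
$$V_t(z)=V(z,u(t))=V(\beta_t+z,v(t)),\qquad P_t=V_t(0),$$
$$B_t=\int|z|^{-\alpha}\big(P_tV_t(z)\big)^{1-1/q}dz.$$
For a process $X$, write $[X]=\mathbb E\int_0^\tau X_t\,dt$. For a kernel $k$, write $Q^k_t=\int k(z)V_t(z)\,dz$.

### 5.1. A pointwise bound for $B$

Define
$$k_N(z)=\begin{cases}N^{2-2\alpha}|z|^{-\alpha},&|z|\le N^{-2},\\ N^{-a}|z|^{-1-a/2},&N^{-2}<|z|\le N^{-1},\\ 0,&|z|>N^{-1}.\end{cases}$$
Since $\alpha<1$ and $0<a\le1$,
$$\int k_N\lesssim1,\qquad N^a\int|z|k_N\,dz\lesssim N^{a-2}+N^{a/2-1}\lesssim N^{-1/2}.\tag{18}$$

**Lemma 9.** For $t\le\tau$ we have $B_t\lesssim N^a(P_t+Q^{k_N}_t+N)$. In particular, $[B]<\infty$.

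*Proof.* Write $k=k_N$ and $Q=Q_t^{k_N}$. Split $\int|z|^{-\alpha}V_t^{1-1/q}dz=Y_1+Y_2+Y_3$ according to the three regions in the definition of $k_N$. We use Hölder's inequality, (6), (18) and $\alpha q=a+2$.

In the first region,
$$Y_1\le N^{2\alpha-2}(\sup V_t)^{1-2/q}\int kV_t^{1/q}\lesssim N^aQ^{1/q}.$$
In the second region $|z|^{-\alpha}=(N^ak)^{2/q}$, so
$$Y_2\le N^{2a/q}\int(kV_t)^{1/q}k^{1/q}V_t^{1-2/q}\lesssim N^{2a/q}Q^{1/q}N^{a(1-2/q)}=N^aQ^{1/q}.$$
In the third region,
$$Y_3\le\Big(\int_{|z|>1/N}|z|^{-a-2}dz\Big)^{1/q}\Big(\int V_t\Big)^{1-1/q}\lesssim N^aN^{1/q}.$$
Hence $B_t\lesssim N^aP_t^{1-1/q}(Q+N)^{1/q}$, and Young's inequality gives the claim. ∎

### 5.2. Itô–Tanaka estimates

Let $G:\mathbb R\times L^2\to\mathbb R$ be continuous, with continuous derivative $D_fG$ in the second variable. Suppose that $\partial_yG$ and $\partial_y^2G$ exist and are continuous on $\mathbb R\times H^1$. Then
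$$G(\beta_\tau,v(\tau))-G(0,v(0))=\int_0^\tau\partial_yG\,d\beta+\int_0^\tau\big(\tfrac12\partial_y^2G+D_fG\,\dot v\big)dt.\tag{19}$$
The usual proof of Itô's formula applies. On each interval of a partition, first vary $\beta$ with $v$ frozen, and then vary $v$. The sums converge because $v$ is adapted, continuous in $H^1$, and absolutely continuous in $L^2$.

**Lemma 10.** We have
$$\mathbb EK(\tau)\le K(0)+C(N^a+[B]).\tag{20}$$
For every even, nonnegative, compactly supported $k\in L^1(\mathbb R)$,
$$\big|[Q^k]-\|k\|_1[P]\big|\lesssim\Big(\int|z|k(z)\,dz\Big)(N^a+[B]).\tag{21}$$

*Proof.* For a bounded, piecewise continuous function $g$, set
$$G(y,f)=\int g(z-y)V_\varepsilon(z,f)\,dz.$$
By (6), $f\mapsto U(\cdot)\Pi f$ is bounded from $L^2$ to $L^q(\mathbb R^{1+d})$. So $G$ has the continuous derivative
$$D_fG(y,f)\phi=2\int g(z-y)\langle F(U(z)\Pi f),U(z)\Pi\phi\rangle\,dz.$$
By (7) and the dispersive estimate,
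$$\|U(z)\Pi\dot v(t)\|_q\lesssim|z-\beta_t|^{-\alpha}\|u(t)\|_q^{q-1}.$$
Therefore, for $t\le\tau$ and uniformly in $\varepsilon$,
$$|G(\beta_t,v(t))|\lesssim\|g\|_\infty N^a,\qquad |D_fG(\beta_t,v(t))\dot v(t)|\lesssim\|g\|_\infty B_t.\tag{22}$$

First take $g=\operatorname{sgn}$. Then $\partial_yG=-2V_\varepsilon(y,f)$ and $\frac12\partial_y^2G=-\partial_zV_\varepsilon(y,f)$. Apply (19) and (22), multiply by $\kappa$, and let $\varepsilon\to0$. Lemma 5 handles the time integral, and the stochastic integral converges in $L^2(\mathbb P)$ by bounded convergence. We obtain, almost surely,
$$\Big|K(\tau)-K(0)+2\kappa\int_0^\tau P_t\,d\beta_t\Big|\lesssim N^a+\int_0^\tau B_t\,dt.$$
Since $P$ is bounded on $[0,\tau]$, taking expectations gives (20).

Next take $g(z)=2\int_{|z|}^\infty(s-|z|)k(s)\,ds$. Then $\|g\|_\infty=\int|z|k$ and $\frac12g''=k-\|k\|_1\delta_0$. Hence
$$\tfrac12\partial_y^2G(y,f)=\int k(z)V_\varepsilon(y+z,f)\,dz-\|k\|_1V_\varepsilon(y,f).$$
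The stochastic integrand in (19) is bounded. Take expectations, use (22), and let $\varepsilon\to0$ by bounded convergence. This gives (21). ∎

Combining Lemma 9 with (21) for $k=k_N$, and using (18), we get
$$[B]\lesssim N^a([P]+hN)+N^{-1/2}(N^a+[B]).$$
For large $N$ the last occurrence of $[B]$ is absorbed. Since $hN\ge1$,
$$[B]\lesssim N^a([P]+hN).\tag{23}$$

### 5.3. A stochastic interaction Morawetz inequality

We use the interaction potential of [CKSTT], in the tensor form of [CGT, PV]. The nonlinear part of (1) preserves $|u|$. It therefore contributes nothing to Itô's formula for this potential, whatever the sign of $\kappa$.

**Lemma 11.** If $d\le3$ and $\sigma\le3/d$, then $[P]\lesssim h^{1/2}N$.

*Proof.* Let $\Lambda=h^{1/2}N\ge1$ and $b(x)=-\Lambda e^{-|x|/\Lambda}$. The function $b+|x|^2/(2\Lambda)$ is convex, because its radial profile is increasing and convex. Also
$$\hat b(\xi)=-c_d(\Lambda^{-2}+|\xi|^2)^{-(d+1)/2},\qquad c_d>0.$$
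Thus $b_\varepsilon=e^{\varepsilon\Delta}b$ is an even Schwartz function with $|b_\varepsilon|\le\Lambda$ and $D^2b_\varepsilon\ge-\Lambda^{-1}\mathrm{Id}$. Define
$$G(y,f)=\iint b_\varepsilon(x-x')\,|U(y)f(x)|^2\,|U(y)f(x')|^2\,dx\,dx'.$$

For a free Schrödinger wave $\Psi(y)$ in $H^1$, and a smooth weight $A$ that is bounded with all its derivatives, the virial identity reads
$$\partial_y^2\int A|\Psi|^2=4\int D^2A(\nabla\bar\Psi,\nabla\Psi)-\int\Delta^2A\,|\Psi|^2.$$
Apply it on $\mathbb R^{2d}$ to $\Psi=U(y)f\otimes U(y)f$ and $A=b_\varepsilon(x-x')$. It shows that $\partial_y G$ and $\partial_y^2G$ have the regularity required in (19).

Put $m=|u|^2$ and $Z=(\nabla_x-\nabla_{x'})(u\otimes u)$. At the point $(\beta_t,v(t))$,
$$\partial_y^2G=4\iint D^2b_\varepsilon(x-x')(\bar Z,Z)-4\iint\Delta^2b_\varepsilon(x-x')\,m(x)m(x').$$
For $t\le\tau$ we have $\|Z\|_2^2\lesssim N^2$. By Plancherel's theorem and $\Lambda\ge1$,
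$$\partial_y^2G\ge-\frac{CN^2}\Lambda+c\int_{|\xi|\ge1}|\xi|^{3-d}e^{-\varepsilon|\xi|^2}|\hat m|^2\,d\xi.$$
Moreover $|G|\lesssim\Lambda$, the derivative $\partial_yG$ is bounded up to time $\tau$, and
$$D_fG\,\dot v=4\kappa\langle(b_\varepsilon*m)u,\,iF(u)\rangle=0.$$

Take expectations in (19) and let $\varepsilon\to0$ by monotone convergence. For $|\xi|\le1$ use $|\hat m|\lesssim\|u_0\|_2^2$. The result is
$$\big[\|m\|^2_{H^{(3-d)/2}}\big]\lesssim\Lambda+hN^2/\Lambda+h\lesssim h^{1/2}N.$$

Finally,
$$\int m^{1+3/d}\lesssim\|m\|^2_{H^{(3-d)/2}}\|m\|_1^{3/d-1}.$$
For $d=3$ this is immediate. For $d=2$ it follows from $\int m^{5/2}\le\|m\|_4^2\|m\|_1^{1/2}$ and $H^{1/2}\subset L^4$. For $d=1$ it follows from $\|m\|_\infty^3\lesssim\|m'\|_2^2\|m\|_1$.

Since $\sigma\le3/d$, we have $P_t\le\int(m+m^{1+3/d})$, and the lemma follows. ∎

### 5.4. Conclusion

If $d\le3$, then (23), Lemma 11 and $a\le1$ give $[B]\lesssim h^{1/2}N^2$.

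If $d\ge4$, apply (21) to $k=(2s)^{-1}\mathbf 1_{[-s,s]}$ with $s=cN^{-a}$. By (6), $Q^k_t\lesssim N^a/s$. Hence
$$[P]\lesssim c^{-1}hN^{2a}+c+cN^{-a}[B].$$
Insert this in (23), and fix $c$ small enough to absorb $[B]$. Since $a\le2/3$ and $hN\ge1$, we get $[B]\lesssim hN^2$.

In both cases (20) yields
$$N^2\,\mathbb P(\tau_N\le h)\le\mathbb EK(\tau)\le K(0)+Ch^{1/2}N^2.$$
The event $\{T^*\le h\}$ is contained in $\{\tau_N\le h\}$. Dividing by $N^2$ and letting $N\to\infty$ proves (17). The constant in (17) depends on the datum only through its mass.

Mass is conserved, so the strong Markov property at $\tau_N$ and (17) give
$$\mathbb P(\tau_N<\infty,\ T^*\le\tau_N+h)\le Ch^{1/2}.$$
On $\{T^*<\infty\}$ we have $\tau_N\uparrow T^*$, so the event on the left occurs for all large $N$. By Fatou's lemma, $\mathbb P(T^*<\infty)\le Ch^{1/2}$. Letting $h\to0$ proves Theorem 2. ∎

## References

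- [BBD] R. Belaouar, A. de Bouard, A. Debussche, *Numerical analysis of the nonlinear Schrödinger equation with white noise dispersion*, Stoch. PDE Anal. Comput. 3 (2015), 103–132.
- [BD] A. de Bouard, A. Debussche, *The nonlinear Schrödinger equation with white noise dispersion*, J. Funct. Anal. 259 (2010).
- [CaG] R. Catellier, M. Gubinelli, *Averaging along irregular curves and regularisation of ODEs*, Stochastic Process. Appl. 126 (2016).
- [Caz] T. Cazenave, *Semilinear Schrödinger Equations*, AMS, 2003.
- [CHL] M.-R. Choi, D. Hundertmark, Y.-R. Lee, *Well-posedness of dispersion managed nonlinear Schrödinger equations*, arXiv:2003.09076.
- [CL] M.-R. Choi, Y.-R. Lee, *Averaging of dispersion managed nonlinear Schrödinger equations*, arXiv:2108.07444.
- [ChG] K. Chouk, M. Gubinelli, *Nonlinear PDEs with modulated dispersion I: Nonlinear Schrödinger equations*, Comm. PDE 40 (2015).
- [CGLLO] K. Chouk, M. Gubinelli, G. Li, J. Li, T. Oh, *Nonlinear PDEs with modulated dispersion II: Korteweg–de Vries equation*, arXiv:1406.7675.
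- [CGT] J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).
- [CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).
- [DT] A. Debussche, Y. Tsutsumi, *1D quintic nonlinear Schrödinger equation with white noise dispersion*, J. Math. Pures Appl. 96 (2011).
- [Du] R. Duboscq, *On Strichartz estimates for a dispersion modulated by a time-dependent deterministic noise*, arXiv:1802.02356.
- [DR] R. Duboscq, A. Réveillac, *On a stochastic Hardy–Littlewood–Sobolev inequality with application to Strichartz estimates for a noisy dispersion*, Ann. H. Lebesgue 5 (2022), 263–274. Preprint version: arXiv:1711.07188.
- [FGH] E. Faou, P. Germain, Z. Hani, *The weakly nonlinear large-box limit of the 2D cubic nonlinear Schrödinger equation*, J. Amer. Math. Soc. 29 (2016).
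- [FGP] F. Flandoli, M. Gubinelli, E. Priola, *Well-posedness of the transport equation by stochastic perturbation*, Invent. Math. 180 (2010).
- [GG1] L. Galeati, M. Gubinelli, *Noiseless regularisation by noise*, Rev. Mat. Iberoam. 38 (2022).
- [GG2] L. Galeati, M. Gubinelli, *Prevalence of $\rho$-irregularity and related properties*, arXiv:2004.00872.
- [Gl] R. T. Glassey, *On the blowing up of solutions to the Cauchy problem for nonlinear Schrödinger equations*, J. Math. Phys. 18 (1977).
- [HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).
- [PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [R] T. Robert, *Remarks on nonlinear dispersive PDEs with rough dispersion management*, arXiv:2410.23038.
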